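# Square-Root Matrix Momentum and Applications to Matrix Norms in Input-Sparsity Time

Claude

*Autonomous unpublished manuscript*

## Abstract

The nuclear norm of a dense matrix can be approximated in time nearly linear in the size of the matrix. For sparse matrices, known running times exceed the number of nonzero entries by a power of the dimension. This gap is closed here. For an arbitrary matrix $A$, a $(1\pm\varepsilon)$ estimate of the nuclear norm is obtained in time $\tilde O(\mathrm{nnz}(A)\varepsilon^{-3})$, and time $\tilde O(\mathrm{nnz}(A)\varepsilon^{-5})$ suffices for all unitarily invariant norms at once.

The method is based on matrix momentum, which Devraj, Bušić and Meyn introduced to give the stochastic heavy ball the behavior of Newton–Raphson without a matrix inverse. For a linear system with matrix $K\succeq I$, it is shown that the effect of the friction matrix $K^{1/2}$ is reproduced by logarithmically many scalar momentum terms. The resulting algorithm needs $\tilde O(\operatorname{trace}K^{1/2})$ coordinate updates. The corresponding count for accelerated coordinate descent is $\sum_i\sqrt{K_{ii}}$, which is never smaller than $\operatorname{trace}K^{1/2}$ and can be polynomially larger.

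## 1. Introduction

This paper concerns the cost of estimating the nuclear norm of a matrix $A\in\mathbb R^{n\times m}$ with singular values $\sigma_1\ge\sigma_2\ge\cdots$:
$$\|A\|_*=\sum_j\sigma_j .\tag{1}$$
The matrix is given as a list of its $\mathrm{nnz}(A)$ nonzero entries. *Nothing is assumed about its rank, its condition number, or its sparsity pattern.*

Time is counted in operations on real numbers, with elementary functions and random draws at unit cost. The notation $\tilde O$ hides factors polylogarithmic in the dimensions, in the reciprocals of the accuracy and the failure probability, and in the eigenvalue bound $\Lambda$ where one appears.

The estimation of (1) will be reduced to linear root finding: for a symmetric $n\times n$ matrix $K\succeq I$, find the zero of the residual $r=b-K\theta$. The algorithms below read one entry of $r$ at a time. Let $N_1,\dots,N_n$ be independent Poisson processes with rates $\nu_1,\dots,\nu_n$, and denote
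$$dF(t)=\sum_{i=1}^n\frac{r_i(t)}{\nu_i}\,e_i\,dN_i(t),\qquad r(t)=b-K\theta(t).$$
This is an unbiased sample of $r(t)\,dt$. Three algorithms are compared, each started at rest from $\theta(0)=0$.

**1. Heavy ball.** For a scalar friction $\gamma>0$,
$$\dot\theta=v,\qquad dv=-\gamma v\,dt+dF .\tag{2}$$

**2. Matrix heavy ball.** For a friction matrix $\Gamma$,
$$\dot\theta=v,\qquad dv=-\Gamma v\,dt+dF .\tag{3}$$

**3. Square-root momentum (SqrtSA).** For weights $c_0,\dots,c_J$ and $\gamma_j=2^j$,
$$\dot\theta=\sum_{j=0}^Jc_jv_j,\qquad dv_j=-\gamma_jv_j\,dt+dF .\tag{4}$$

A discretization of (3) with step $h$ has momentum matrix $I-h\Gamma$. The PolSA algorithm of Devraj et al. (2018) takes $\Gamma$ proportional to the negative Jacobian, which here is $K$. Their idea, that the momentum should be a function of the Jacobian, is the starting point for this work. Algorithm (4) is designed to imitate (3) with $\Gamma=K^{1/2}$.

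**Goals.** The aim is an estimate of (1) with (i) *small relative error* and (ii) *running time nearly linear in* $\mathrm{nnz}(A)$.

*Why is this difficult?* Singular values near the average $\|A\|_*/n$ can carry a constant fraction of the norm, while $\sigma_1$ may be of order $n$ times larger. The linear systems that resolve the small singular values are thus badly conditioned. Moreover, a coordinate method may spend most of its time on a few dense rows. Both obstacles are removed:

(i) SqrtSA solves $K\theta=b$ while visiting row $i$ only $\tilde O((K^{1/2})_{ii})$ times. The cost of a visit is nearly proportional to the number of nonzero entries in the row.

(ii) If each row of $A$ is regularized according to its number of nonzero entries, the total cost of these visits is $\tilde O(\mathrm{nnz}(A)/\varepsilon)$. It follows that the nuclear norm, and every other unitarily invariant norm, can be approximated in nearly linear time.

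The precise statements are Propositions 1, 2 and 4.

**Literature survey.** Musco et al. (2018) gave the first algorithms for (1) that are faster than matrix multiplication. For $n\times n$ matrices their bounds include $\tilde O(n^{2.18}\varepsilon^{-3})$ in general, and $\tilde O((\mathrm{nnz}(A)n^{1/3}+n^2)\varepsilon^{-3})$ under uniform row sparsity. They obtain nearly linear time for the Schatten $p$-norms with $p\ge2$. They also show, by reduction from triangle detection, that the polynomial dependence on $1/\varepsilon$ is unlikely to be removable.

For fixed $\varepsilon$, the dense exponent was lowered to $2.11$ by Dereziński et al. (2025), and then to $2$ by Dereziński and Sidford (2025). The latter paper is the closest to this one in its conclusions. It uses recursive preconditioning, and it also solves linear systems under a bound on a generalized mean of the singular values. Its running times contain a term quadratic in the dimension. To our knowledge, it has remained open whether the nuclear norm of a general sparse matrix can be approximated in nearly linear time.

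Accelerated coordinate descent originates with Nesterov (2012), and its sparse implementation with Lee and Sidford (2013). For $K\succeq I$, the count of $\tilde O(\sum_i\sqrt{K_{ii}})$ updates is due to Allen-Zhu et al. (2016) and Nesterov and Stich (2017).

Several ingredients are borrowed:

- Averaging velocities with different damping is the *aggregated momentum* of Lucas et al. (2019).
- Yarotsky (2025) showed that long memory improves the asymptotic rate of stochastic gradient descent under power-law spectra. This is the closest antecedent of Proposition 1.
- Square-root friction, and its imitation by a memory kernel, have precedents in Langevin sampling (Chak et al., 2023; Ceriotti et al., 2010).
- Poisson clocks are used as in Even et al. (2021).
- The sampling rates are computed by combining random projection (Spielman and Srivastava, 2011) with a homotopy in the regularization (Kapralov et al., 2014).
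- The passage from linear solvers to norms through a histogram of singular values follows Musco et al. (2018).

The new ingredients are the bound in terms of the diagonal of $K^{1/2}$, valid for every spectrum, and the regularization in Lemma 5.

## 2. Momentum methods and linear systems

### 2.1 Motivation & Insights

This subsection explains the design and is not used in the proofs.

Consider (3) with $\Gamma=\gamma(K)$. Along an eigenvector of $K$ with eigenvalue $\lambda$, the mean residual obeys
$$\ddot r+\gamma(\lambda)\dot r+\lambda r=0 .$$
Performance is governed by two integrals:
$$\int_0^\infty r^2\,dt=\begin{cases}\dfrac1{2\gamma(\lambda)}+\dfrac{\gamma(\lambda)}{2\lambda}&\text{if } r(0)=1,\ v(0)=0,\\[2ex] \dfrac{\lambda}{2\gamma(\lambda)}&\text{if } r(0)=0,\ v(0)=1.\end{cases}$$
The first measures how long the initial condition persists. It is at most one whenever $1\le\gamma(\lambda)\le\lambda$. The second measures how strongly sampling noise is amplified, and the argument of Section 3 shows that the rates $\nu_i=(K\Gamma^{-1})_{ii}$ are enough to control it. The residual is then halved with $O(\operatorname{trace}K\Gamma^{-1})$ samples.

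Three choices stand out:

(i) Scalar friction $\Gamma=I$ gives $\operatorname{trace}K$, as for ordinary coordinate descent.

(ii) The PolSA choice $\Gamma=K$ gives $n$. As with Newton–Raphson, the conditioning has disappeared. However, the friction term now requires full products with $K$, and the flow is stiff.

(iii) The intermediate choice $\Gamma=K^{1/2}$ gives $\operatorname{trace}K^{1/2}$.

The third choice appears to be the hardest to implement, but it requires no matrix operation. The mode with eigenvalue $\lambda$ oscillates at a frequency of order $\sqrt\lambda$, so friction $\sqrt\lambda$ is *friction proportional to frequency*. This can be applied to each coordinate separately by a scalar filter. In (4), the velocity $v_j$ absorbs energy at frequencies near $2^j$, and together the velocities cover the spectrum.

### 2.2 Square-root momentum and SqrtSA

The parameters in (4) are
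$$J=\lceil\log_4\Lambda\rceil,\qquad c_0=\tfrac12,\qquad c_1=\dots=c_J=\tfrac1{2J},$$
so that $\sum_jc_j=1$. The following assumptions are used:

**(A1)** $K$ is symmetric, and $I\preceq K\preceq\Lambda I$ for a known $\Lambda\ge4$.

**(A2)** $K$ is given as a product $BC^T$ of two sparse matrices. The total number of nonzero entries in row $i$ of $B$ and row $i$ of $C$ is denoted $s_i$.

**(A3)** The rates satisfy $\nu_i\ge20J\,(K^{1/2})_{ii}$ for each $i$.

**Proposition 1.** *Under (A1) and (A3), the residual of SqrtSA satisfies*
$$\mathsf E\int_0^\infty\|r(t)\|^2\,dt\le10\,\|b\|^2 .$$

The proof is given in Section 3.

Assumption (A3) involves a matrix that is not available. Suitable rates can be computed by the algorithm itself, which leads to the next result. Its proof is in Appendix B.

**Proposition 2.** *Under (A1) and (A2), there is an algorithm that, given $b$ and $\eta,\delta\in(0,1)$, with probability at least $1-\delta$ returns $\theta$ satisfying $\|b-K\theta\|\le\eta\|b\|$ in time*
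$$\tilde O\Big(\sum_{i=1}^ns_i\,(K^{1/2})_{ii}\Big).\tag{5}$$

Since $K\succeq I$, the output also satisfies $\|\theta-K^{-1}b\|\le\eta\|b\|$.

### 2.3 Applications

In both examples the matrix has at most $s$ nonzero entries in each row.

**Positive definite systems.** Suppose $M\succeq\mu I$ for a known $\mu>0$, and take $K=B=M/\mu$ and $C=I$. The time is $\tilde O(s\operatorname{trace}(M^{1/2})/\sqrt\mu)$. Jensen's inequality gives $(M^{1/2})_{ii}\le\sqrt{M_{ii}}$, so up to logarithms this is never worse than the bound for accelerated coordinate descent.

For example, let $M$ have eigenvalues $(n/j)^2$, $1\le j\le n$, and constant diagonal. Then $\operatorname{trace}M^{1/2}$ is of order $n\log n$, while $\sum_i\sqrt{M_{ii}}$ is of order $n^{3/2}$.

**General systems.** Suppose $A$ is square with $\sigma_n\ge\sigma$ for a known $\sigma>0$. Take $B=C=A/\sigma$ and return $x=A^T\theta/\sigma^2$. This solves $Ax=b$ to relative residual $\eta$ in time $\tilde O(s\|A\|_*/\sigma)$. The relevant condition number is thus the ratio of the *average* singular value to the smallest.

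## 3. Variance analysis of the SqrtSA algorithm

The mean of the state $X=(r,v_0,\dots,v_J)$ follows the linear flow
$$\dot r=-K\sum_jc_jv_j,\qquad\dot v_j=r-\gamma_jv_j .\tag{6}$$
In an eigenbasis of $K$ this separates into scalar systems. The next lemma shows that each responds to noise as if its friction were at least of order $\sqrt\lambda/J$. Its proof is in Appendix A.

**Lemma 3.** *Consider (6) with $K$ replaced by a scalar $\lambda\in[1,\Lambda]$. The system is exponentially stable, and:*

*(i) If $r(0)=1$ and $v_j(0)=0$ for all $j$, then $\int_0^\infty r^2\,dt\le5$.*

*(ii) If $r(0)=0$ and $v_j(0)=1$ for all $j$, then $\int_0^\infty r^2\,dt\le10J\sqrt\lambda$.*

**Proof of Proposition 1.** Let $V(X)$ be the integral of $\|r\|^2$ over $[0,\infty)$ along the solution of (6) started from $X$. By Lemma 3, $V$ is a finite, nonnegative quadratic form. Its derivative along (6) is $-\|r\|^2$.

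Denote $\xi_i=(0,e_i,\dots,e_i)$. Expanding $b$ and $e_i$ in eigenvectors of $K$ and applying Lemma 3 gives
$$V(X(0))\le5\|b\|^2,\qquad V(\xi_i)\le10J\,(K^{1/2})_{ii}\le\nu_i/2 .\tag{7}$$

At a jump of $N_i$, the state of (4) changes by $r_i\xi_i/\nu_i$. Since $V$ is quadratic,
$$\nu_i\big[V(X+r_i\xi_i/\nu_i)-V(X)\big]=r_i\nabla V(X)\cdot\xi_i+r_i^2\,V(\xi_i)/\nu_i .$$
The linear terms, summed over $i$ and added to the drift between jumps, give the derivative of $V$ along (6). Hence the generator $\mathcal A$ of the process satisfies
$$\mathcal AV(X)=-\|r\|^2+\sum_ir_i^2\,\frac{V(\xi_i)}{\nu_i}\le-\tfrac12\|r\|^2 .$$

Each jump multiplies $\|X\|$ by at most a constant, so all moments are finite on bounded time intervals and Dynkin's formula applies. It gives
$$\tfrac12\,\mathsf E\int_0^t\|r\|^2\le V(X(0))\qquad\text{for every }t.$$
The result follows from (7). ∎

## 4. Application to matrix norms

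Delete the zero rows and columns of $A$, and transpose if necessary so that $n\le m$. The Ky Fan norms are denoted $\|A\|_{(k)}=\sigma_1+\dots+\sigma_k$.

Every unitarily invariant norm has the form $\phi(\sigma)$ for a symmetric gauge function $\phi$. The Fan dominance theorem states that, for nonnegative nonincreasing vectors, domination of all partial sums implies domination of every such $\phi$ (Bhatia, 1997, Chapter IV).

**Proposition 4.** *For any matrix $A$ and any $\varepsilon,\delta\in(0,1)$, each of the following can be computed with probability at least $1-\delta$:*

*(i) In time $\tilde O(\mathrm{nnz}(A)\varepsilon^{-3})$, a number within a factor $1\pm\varepsilon$ of $\|A\|_*$.*

*(ii) In time $\tilde O(\mathrm{nnz}(A)\varepsilon^{-5})$, a vector $\hat\sigma$ such that, for every symmetric gauge function $\phi$,*
$$(1-\varepsilon)\,\phi(\sigma)\le\phi(\hat\sigma)\le(1+\varepsilon)\,\phi(\sigma).$$

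Part (ii) covers all Ky Fan norms and all Schatten $p$-norms with $p\ge1$.

Let $z_i\ge1$ be the number of nonzero entries in row $i$, and $z=\sum_iz_i=\mathrm{nnz}(A)$. Fix $k\le n$, $\varepsilon\le1/10$, and a number $Y\ge\|A\|_{(k)}$. Define
$$D=\operatorname{diag}\Big(\varepsilon Y\Big[\frac1k+\frac{z_i}z\Big]\Big),\qquad H=AA^T+D^2 .\tag{8}$$
Dense rows receive more regularization, so that SqrtSA visits them less often. Let $\tau_1\ge\dots\ge\tau_n$ be the eigenvalues of $H^{1/2}$, and denote
$$h_\ell=\tau_1+\dots+\tau_\ell,\qquad R_\omega=\omega^2(H+\omega^2I)^{-1}.$$

**Lemma 5.** *The following hold for (8):*

*(i) $\|A\|_{(\ell)}\le h_\ell\le\|A\|_{(\ell)}+2\varepsilon Y$ for each $\ell\le k$, and $\varepsilon Y/n\le\tau_n\le\tau_1\le2Y$.*

*(ii) For any $\omega>0$ and any vector $g$, the product $R_\omega g$ can be computed with error at most $\eta\|g\|$ in time $\tilde O(z/\varepsilon)$, with probability at least $1-\delta$.*

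**Proof.** The $\tau_j$ are the singular values of $[A,\ D]$. Since $H\succeq AA^T$, we have $\tau_j\ge\sigma_j$. The triangle inequality and $\|D\|_{(\ell)}\le2\varepsilon Y$ give the upper bound on $h_\ell$, and hence on $\tau_1$. Also $\tau_n\ge\min_iD_{ii}\ge\varepsilon Y/n$. This proves (i).

For (ii), denote
$$D_\omega=(D^2+\omega^2I)^{1/2},\qquad G=D_\omega^{-1}A,\qquad K=I+GG^T .$$
Then $R_\omega=(\omega D_\omega^{-1})K^{-1}(\omega D_\omega^{-1})$ with $\|\omega D_\omega^{-1}\|\le1$, so one solve with $K$ to accuracy $\eta$ suffices. Assumption (A1) holds with $\Lambda=1+(n/\varepsilon)^2$. Assumption (A2) holds with $B=C=[I,\ G]$ and $s_i\le4z_i$.

It remains to bound (5). The polar decomposition gives $(GG^T)^{1/2}=GU$ with $\|U\|\le1$, and $K^{1/2}\preceq I+(GG^T)^{1/2}$. With $y_i=z_i/(D_\omega)_{ii}$, it follows that
$$\sum_iz_i(K^{1/2})_{ii}\le z+\operatorname{trace}\big(\operatorname{diag}(y)AU\big)\le z+\sum_jy_j^\downarrow\sigma_j .$$
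The last step is von Neumann's trace inequality, and $y^\downarrow$ is the decreasing rearrangement of $y$.

By (8), $y_i\le\min(z,kz_i)/(\varepsilon Y)$. Hence $\max_iy_i\le z/(\varepsilon Y)$ and $\sum_iy_i\le kz/(\varepsilon Y)$. Under these two constraints,
$$\sum_jy_j^\downarrow\sigma_j\le\frac z{\varepsilon Y}\,\|A\|_{(k)}\le\frac z\varepsilon .$$
Proposition 2 completes the proof. ∎

The next lemma converts products with $R_\omega$ into estimates of $h_\ell$. Its proof is in Appendix C.

**Lemma 6.** *Each of the following can be computed with probability at least $1-\delta$:*

*(i) In time $\tilde O(z\varepsilon^{-5})$, numbers $\hat h_\ell$ with $e^{-6\varepsilon}h_\ell\le\hat h_\ell\le e^{6\varepsilon}h_\ell$ for all $\ell\le k$.*

*(ii) In time $\tilde O(z\varepsilon^{-3})$, an estimate of $h_n$ with relative error $O(\varepsilon)$.*

**Proof of Proposition 4.** Each call to a subroutine uses fresh randomness, and $\delta$ is divided among the calls.

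The first step is to obtain a good value of $Y$ for a given $k$. Begin with $Y=\sqrt n\,\|A\|_F$, which lies between $\|A\|_{(k)}$ and $n\|A\|_{(k)}$. Apply Lemma 6 (i) with $\varepsilon=1/20$, and replace $Y$ by $Y'=e^{6\varepsilon}\hat h_k$. By Lemma 5 (i),
$$\|A\|_{(k)}\le Y'\le2\|A\|_{(k)}+Y/5 .$$
After $\lceil\log_2n\rceil$ repetitions we have $\|A\|_{(k)}\le Y\le4\|A\|_{(k)}$. The time required is $\tilde O(z)$.

For (i), take $k=n$. Then $\|A\|_*\le h_n\le(1+8\varepsilon)\|A\|_*$, and Lemma 6 (ii) applies.

For (ii), let $k$ range over the powers of two below $n$, together with $n$. Every $\ell\le n$ lies in $[k/2,k]$ for one such $k$. In that case $Y\le4\|A\|_{(k)}\le8\|A\|_{(\ell)}$, and Lemmas 5 and 6 give
$$e^{-6\varepsilon}\|A\|_{(\ell)}\le\hat h_\ell\le e^{22\varepsilon}\|A\|_{(\ell)} .\tag{9}$$

Let $\Phi$ be the least concave nondecreasing majorant of the points $(0,0)$ and $(\ell,\hat h_\ell)$, $1\le\ell\le n$. The upper bound in (9) is itself such a majorant. Hence $\Phi(0)=0$, and $\Phi(\ell)$ also satisfies (9).

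The vector $\hat\sigma_\ell=\Phi(\ell)-\Phi(\ell-1)$ is nonnegative and nonincreasing, with partial sums $\Phi(\ell)$. Fan dominance gives
$$e^{-6\varepsilon}\phi(\sigma)\le\phi(\hat\sigma)\le e^{22\varepsilon}\phi(\sigma).$$
In both parts, dividing $\varepsilon$ by a constant completes the proof. ∎

## 5. Conclusions

Matrix momentum was proposed as a way to optimize the asymptotic covariance of stochastic approximation. It also improves running times for deterministic problems, where that covariance is zero. The friction matrix $K^{1/2}$ can be imitated by scalar recursions, and this is exactly enough to approximate the nuclear norm in nearly linear time.

Several questions remain:

(i) The powers of $1/\varepsilon$ and the logarithmic factors have not been optimized. The analysis is in exact arithmetic, and no experiments are reported.

(ii) The Schatten quasi-norms with $p<1$ are not covered, since they do not control the trace in Lemma 5.

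(iii) It would be of interest to extend Proposition 1 to nonlinear root finding, and to temporal difference learning, where the Jacobian is not symmetric.

# Appendix

## A. Proof of Lemma 3

In this section, norms and inner products are those of $L^2[0,\infty)$. Denote
$$u=\sum_kc_kv_k,\qquad\mathcal E=r^2+\lambda\sum_kc_kv_k^2 .$$
From (6),
$$\dot{\mathcal E}=-2\lambda\sum_kc_k\gamma_kv_k^2 .\tag{10}$$
If $\mathcal E$ is constant along a trajectory, then every $v_k$ vanishes, and so does $r=\dot v_k+\gamma_kv_k$. LaSalle's principle gives asymptotic stability, which for a linear system is exponential.

Fix any $j$ with $\gamma_j\le\sqrt\lambda$, and denote
$$\mathcal E_0=\mathcal E(0),\qquad Q=\frac{\mathcal E_0}{2c_j\gamma_j}.$$
We show that $\|r\|^2\le5Q$ for both initial conditions in the lemma. In each case $r(0)v_k(0)=0$ for all $k$.

Integrating (10) gives
$$\lambda\|v_j\|^2\le Q,\qquad\sup_t|r(t)|\le\sqrt{\mathcal E_0}.\tag{11}$$
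Integrating the derivative of $ru$ gives
$$\lambda\|u\|^2=\|r\|^2-\sum_kc_k\gamma_k\langle r,v_k\rangle .\tag{12}$$

Write $v_k=v_k(0)e^{-\gamma_kt}+\tilde v_k$. Then $r=\dot{\tilde v}_k+\gamma_k\tilde v_k$ and $\tilde v_k(0)=0$, so $\langle r,\tilde v_k\rangle=\gamma_k\|\tilde v_k\|^2\ge0$. With (11), this yields
$$\gamma_k\langle r,v_k\rangle\ge-|v_k(0)|\sqrt{\mathcal E_0}.$$
By Cauchy–Schwarz, $\sum_kc_k|v_k(0)|\le\sqrt{\mathcal E_0/\lambda}$. Substituting into (12), and using $\gamma_j\le\sqrt\lambda$ and $c_j\le\frac12$,
$$\lambda\|u\|^2\le\|r\|^2+\mathcal E_0/\sqrt\lambda\le\|r\|^2+Q .\tag{13}$$

Finally, integrate the derivative of $rv_j$, and apply (11) and (13):
$$\|r\|^2=\lambda\langle u,v_j\rangle+\gamma_j\langle r,v_j\rangle\le\big(\sqrt\lambda\,\|u\|+\|r\|\big)\sqrt\lambda\,\|v_j\|\le2\sqrt{Q\,(\|r\|^2+Q)} .$$
Hence $\|r\|^2\le(2+2\sqrt2)Q\le5Q$.

In case (i), $\mathcal E_0=1$, and the choice $j=0$ gives $Q=1$.

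In case (ii), $\mathcal E_0=\lambda$. The choice $j=\lfloor\log_4\lambda\rfloor\le J$ gives $\gamma_j>\sqrt\lambda/2$ and $c_j\ge1/(2J)$, so $Q\le2J\sqrt\lambda$. ∎

## B. Proof of Proposition 2

The result is first proved when suitable rates are supplied. It is then shown how to compute them.

### B.1 Known rates

**Lemma 7.** *Under (A1) and (A2), suppose that numbers $w_i\ge(K^{1/2})_{ii}$ are given. Then the conclusion of Proposition 2 holds with time $\tilde O(\sum_is_iw_i)$.*

**Proof.** Take $\nu_i=20Jw_i$. A *stage* consists of running (4) until an independent time that is uniform on $[0,40]$. By Proposition 1, a stage multiplies the expected squared residual by at most $1/4$.

Run $p=\lceil\log_2(2n/(\eta\delta))\rceil$ stages, each with the current residual as its right-hand side, and add their outputs. By Markov's inequality, the final residual exceeds $\eta\|b\|$ with probability at most $\delta/2$.

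The total number of jumps of $N_i$ is dominated by a Poisson variable with mean $40p\nu_i$. Since $\nu_i\ge20$, the Chernoff bound shows that with probability at least $1-\delta/2$ this number is at most $80p\nu_i$ for every $i$.

It remains to bound the cost of a jump. Generating its time and index costs $O(\log n)$. Integrating (4) gives
$$\theta(t)=\sum_j\frac{c_j}{\gamma_j}\big(F(t)-v_j(t)\big),\qquad F(0)=0.$$
Store the vectors $F$, $v_j$, $C^TF$ and $C^Tv_j$, keeping with each entry the time of its last update. Between jumps, $F$ is constant and $v_j$ decays as $e^{-\gamma_jt}$. Any stored entry can therefore be brought up to date in constant time.

At a jump of $N_i$, the value $r_i=b_i-(BC^T\theta)_i$ involves only the entries of $C^T\theta$ in the support of row $i$ of $B$. The jump changes entry $i$ of $F$ and $v_j$, and the entries of $C^TF$ and $C^Tv_j$ in the support of row $i$ of $C$. Its cost is $O(Js_i)$.

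Initializing a stage and computing its final residual cost $O(J\sum_is_i)$, once zero columns are discarded. This is within the stated bound because $w_i\ge1$. ∎

### B.2 Computing the rates

For $0<\alpha\le1$, denote $K_\alpha=\alpha K+(1-\alpha)I$. These matrices commute and increase with $\alpha$, and $K_{4\alpha}\preceq4K_\alpha$ for $\alpha\le1/4$. Each satisfies (A1). Each satisfies (A2) with $s_i$ replaced by $s_i+2$.

Call $w$ *$\beta$-valid* for a matrix $M$ if
$$(M^{1/2})_{ii}\le w_i\le\beta\,(M^{1/2})_{ii}\qquad\text{for all }i.$$
The constant vector $w_i=2$ is $2$-valid for $K_\alpha$ when $\alpha=4^{-J}$, since then $I\preceq K_\alpha\preceq2I$. If $w$ is $\beta$-valid for $K_\alpha$, then $2w$ is $2\beta$-valid for $K_{4\alpha}$.

We show that, given a $\beta$-valid vector $w$ for $M=K_\alpha$, one can compute a $132^2$-valid vector for $M$ in time $\tilde O(\sum_is_iw_i)$. Define
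$$f(\lambda)=\sum_{j=0}^J2^{j/2}\frac{\lambda}{\lambda+4^j}.$$
For $1\le\lambda\le4^J$,
$$\tfrac13\lambda^{1/4}\le f(\lambda)\le5\lambda^{1/4}.\tag{14}$$
The lower bound comes from the term $j=\lfloor\log_4\lambda\rfloor$. For the upper bound, the terms with $4^j\le\lambda$ sum to at most $\lambda^{1/4}/(1-2^{-1/2})$, and the others to at most $\lambda^{1/4}/(1-2^{-3/2})$.

Computing $f(M)g$ requires one solve with each of the matrices
$$\frac{M+4^jI}{1+4^j}=K_{\alpha/(1+4^j)},\qquad0\le j\le J.$$
Their square roots are dominated by $M^{1/2}$, so Lemma 7 applies with the given $w$. Taking $\eta$ inverse polynomial in $\Lambda$ and $1+\|g\|$ yields $f(M)g$ with error at most $1/12$.

Draw $O(\log(nJ/\delta))$ independent standard Gaussian vectors $g$. The entry $(f(M)g)_i$ is centered Gaussian with variance $(f(M)^2)_{ii}$. By the chi-squared tail bound, except with probability $\delta/(4J)$, its empirical root mean square is within a factor of two of its standard deviation for every $i$.

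Let $\rho_i$ be the root mean square of the computed entries. By (14), and since $(M^{1/2})_{ii}\ge1$,
$$\tfrac1{12}\sqrt{(M^{1/2})_{ii}}\le\rho_i\le11\sqrt{(M^{1/2})_{ii}} .$$
Thus the vector with entries $144\rho_i^2$ is $132^2$-valid for $M$.

Alternate the step $\alpha\mapsto4\alpha$ with this refinement. After $J$ rounds we obtain a $132^2$-valid vector for $K$. Every vector used along the way satisfies $w_i\le2\cdot132^2\,(K^{1/2})_{ii}$, and the number of solves is polylogarithmic. A last application of Lemma 7, with a union bound over all the solves, proves Proposition 2. ∎

## C. Proof of Lemma 6

We use Hutchinson's estimator in the following form (Roosta-Khorasani and Ascher, 2015). If $M\succeq0$, then the average of $g^TMg$ over $O(\varepsilon^{-2}\log(2/\delta))$ independent uniform sign vectors $g$ lies within a factor $e^{\pm\varepsilon}$ of $\operatorname{trace}M$, with probability at least $1-\delta$.

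### C.1 Partial sums

Denote $\chi(\omega)=\#\{j:\tau_j\ge\omega\}$, so that
$$h_\ell=\int_0^\infty\min(\ell,\chi(\omega))\,d\omega .\tag{15}$$
The matrix $S_\omega=I-2R_\omega$ has eigenvalues $\tanh\log(\tau_j/\omega)$. The count $\chi(\omega)$ is estimated by applying a polynomial step function to $S_\omega$.

**The polynomial.** Let $T_p$ be the Chebyshev polynomial of degree $p$, and $a=\varepsilon/2$. Define
$$q(x)=\frac1W\int_{-1}^xT_p(1+a^2-y^2)^2\,dy,$$
with $W$ chosen so that $q(1)=1$. The integrand is at most one for $a\le|y|\le1$, and at least $(1+a)^{2p}/4$ for $|y|\le a/2$. Hence $W\ge n/\varepsilon$ for some $p=O(\varepsilon^{-1}\log(n/\varepsilon))$.

The polynomial $q$ has degree $L=4p+1$ and maps $[-1,1]$ into $[0,1]$. It is at most $\varepsilon/n$ on $[-1,-a]$, and at least $1-\varepsilon/n$ on $[a,1]$. Since $\tanh\varepsilon\ge a$,
$$(1-\varepsilon)\,\chi(e^{\varepsilon}\omega)\le\operatorname{trace}q(S_\omega)\le\chi(e^{-\varepsilon}\omega)+\varepsilon .\tag{16}$$

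**Inexact products.** The Chebyshev coefficients of $q$ are at most $2$ in magnitude, and are computed in $O(L^2)$ operations. Compute $T_l(S_\omega)g$ for $l\le L$ by the three-term recurrence, using Lemma 5 (ii) with $\eta=\varepsilon/(16nL^3)$.

Each step introduces an error of at most $4\eta$ times the norm of the current vector. This error is propagated by a Chebyshev polynomial of the second kind in $S_\omega$, whose norm is at most $L$. By induction, every computed vector has error at most $8\eta L^2\|g\|$ and norm at most $2\|g\|$. For a sign vector $g$, the error in $g^Tq(S_\omega)g$ is therefore at most $16\eta L^3n=\varepsilon$.

**The counts.** Apply Hutchinson's estimator to $q(S_\omega)$, and replace the result by zero if it is below $1/2$. Call the outcome $\hat\chi(\omega)$. Since $\chi$ is integer valued and $\varepsilon\le1/10$, the additive errors are absorbed, and (16) gives
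$$e^{-4\varepsilon}\chi(e^{\varepsilon}\omega)\le\hat\chi(\omega)\le e^{4\varepsilon}\chi(e^{-\varepsilon}\omega).$$

Do this on a geometric grid with ratio $e^\varepsilon$, starting at $\varepsilon Y/n$ and covering $[\varepsilon Y/n,\,2Y]$. Within this interval, extend $\hat\chi$ by its value at the nearest grid point below. Set $\hat\chi=n$ to the left of the interval and $\hat\chi=0$ to the right. By Lemma 5 (i), for every $\omega>0$,
$$e^{-4\varepsilon}\chi(e^{2\varepsilon}\omega)\le\hat\chi(\omega)\le e^{4\varepsilon}\chi(e^{-2\varepsilon}\omega).$$
Substituting $\hat\chi$ for $\chi$ in (15) gives $\hat h_\ell$ within a factor $e^{\pm6\varepsilon}$ of $h_\ell$.

There are $\tilde O(\varepsilon^{-1})$ grid points, $\tilde O(\varepsilon^{-2})$ sign vectors for each, and $\tilde O(\varepsilon^{-1})$ products for each vector. Each product costs $\tilde O(z/\varepsilon)$. This proves (i).

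### C.2 The full sum

Let $\Delta=1/\log(1/\varepsilon)$ and $\omega_l=e^{l\Delta}$. The Fourier transform of $\operatorname{sech}x$ is $\pi\operatorname{sech}(\pi\xi/2)$. Poisson summation then gives, for every $\tau>0$,
$$\frac{2\Delta}\pi\sum_{l\in\mathbb Z}\frac{\omega_l\tau^2}{\tau^2+\omega_l^2}=\frac{\tau\Delta}\pi\sum_{l\in\mathbb Z}\operatorname{sech}(l\Delta-\log\tau)=\tau\big(1+O(e^{-\pi^2/\Delta})\big)=\tau\big(1+O(\varepsilon)\big).$$

Retain only the $\tilde O(1)$ terms with $\varepsilon^2Y/n\le\omega_l\le2Y/\varepsilon$. For $\tau\in[\varepsilon Y/n,\,2Y]$, the omitted terms contribute $O(\varepsilon)\tau$, because $\operatorname{sech}x\le2e^{-|x|}$. Summing over the retained indices, the positive semidefinite matrix
$$M=\frac{2\Delta}\pi\sum_l\omega_l\,(I-R_{\omega_l})$$
satisfies $\operatorname{trace}M=(1+O(\varepsilon))\,h_n$.

Apply Hutchinson's estimator to $M$. Since $\omega_l\le2Y/\varepsilon$ and $h_n\ge\varepsilon Y$, taking $\eta$ polynomially small in $\varepsilon/n$ in Lemma 5 (ii) keeps the numerical error below $\varepsilon h_n$. There are $\tilde O(\varepsilon^{-2})$ products, each costing $\tilde O(z/\varepsilon)$. This proves (ii). ∎
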